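\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbf{Z}}
\def\N{\mathbf{N}}
\def\Sig{\Sigma}
\def\CP{\mathbf{CP}^{2}}
\def\CPb{\overline{\mathbf{CP}}{}^{2}}
\def\CE{\mathcal{E}}

\title{Construction of unrecognizable cohomology $S^{2}\times S^{2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth $4$-manifolds with the integral cohomology ring of $S^{2}\times S^{2}$ for which simple connectivity is undecidable. The simply connected ones are diffeomorphic to $S^{2}\times S^{2}$. Hence no algorithm recognizes $S^{2}\times S^{2}$, either up to homeomorphism or up to diffeomorphism, and the same holds for $\CP\#\CPb$. The main step is the construction of an integral homology $4$-sphere whose fundamental group contains every finitely presented group. This homology sphere is unrecognizable as well.
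\end{abstract}

\maketitle

\section{Introduction}

This article shows that there is no general method for deciding whether a $4$-manifold with the integral cohomology of $S^{2}\times S^{2}$ is homeomorphic to $S^{2}\times S^{2}$. Akhmedov \cite{A} obtained symplectic manifolds with this cohomology from twisted fiber sums of products $M_{K}\times S^{1}$, where $M_K$ is the $0$-surgery on a fibered knot. By Freedman's theorem \cite{F}, such a manifold is homeomorphic to $S^{2}\times S^{2}$ exactly when it is simply connected. In constructions of this kind the homology is easy to control and the fundamental group is not; see \cite{B2}, \cite{W} for recent work on particular candidates.

Call a closed smooth $4$-manifold $M$ \emph{unrecognizable} if no algorithm decides whether a given triangulated closed $4$-manifold is homeomorphic to $M$, and none decides whether it is diffeomorphic to $M$. Markov \cite{M} proved that $\#_{n}(S^{2}\times S^{2})$ is unrecognizable for some $n$. For homeomorphism, the bound was lowered to $n=14$ in \cite{CL}, \cite{Sh}, to $n=12$ by Gordon \cite{Go} and to $n=9$ by Tancer \cite{T}. The best bounds known to us are $n=7$ for homeomorphism and $n=9$ for diffeomorphism \cite{KLR}. We reach $n=1$ in both categories.

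\begin{thm}\label{main1}
Let $X$ be $S^{2}\times S^{2}$ or $\CP\#\CPb$. There is a computable family of closed triangulated smooth $4$-manifolds $X_{v}$, all with the integral cohomology ring of $X$, such that each $X_{v}$ either is diffeomorphic to $X$ or has infinite fundamental group, and no algorithm decides which case occurs. Consequently $X$ is unrecognizable, and so is $M\# X$ for every closed connected smooth $4$-manifold $M$.
\end{thm}

In dimensions at least five, every finitely presented group with $H_{1}=H_{2}=0$ is the fundamental group of a homology sphere \cite{K}. Hausmann and Weinberger \cite{HW} showed that this fails in dimension four. Our second result, which is the main step toward the first, says that there is nevertheless no restriction on finitely presented subgroups.

\begin{thm}\label{main2}
There is a smooth integral homology $4$-sphere $\Sig$ whose fundamental group contains a copy of every finitely presented group, and so has unsolvable word problem. The manifold $\Sig$ is unrecognizable, even among integral homology $4$-spheres.
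\end{thm}

We do not settle the recognition problem for $S^{4}$ or for $\CP$.

In Markov's construction every relator raises the Euler characteristic by two. We avoid most of this cost by starting from pieces of the form $S^{1}\times(\text{$3$-manifold})$, glued with their circle factors in different directions as in \cite{A}. One of them comes from the Whitehead link. Only two relators then have to be added by surgery. As in Thompson's groups (compare \cite{MT}), these relators imply infinitely many commutation relations. The commutation relations in turn split the relator of the Whitehead link into as many independent relations as we wish.

Section 2 collects facts on knots and surgery, and Section 3 the group theory that we quote. In Section 4 we build $\Sig$ and study its fundamental group. Section 5 constructs the manifolds $X_{v}$ and completes both proofs.

\section{Preliminaries}

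We write $u^{v}=v^{-1}uv$. Permutations act on the right, and $\N=\{1,2,\dots\}$.

\subsection{Knots and $3$-manifolds}

For a knot $K\subset S^{3}$, let $E_{K}$ be its exterior, $\pi_{K}=\pi_{1}(E_{K})$, and $\mu,\lambda$ its meridian and Seifert longitude. The meridian normally generates $\pi_{K}$. From now on $K$ is the trefoil and $O$ is the unknot. The peripheral subgroup $\langle\mu,\lambda\rangle\cong\Z^{2}$ is a proper subgroup of $\pi_{K}$.

There is an element $\delta\in\pi_{K}$ such that $\mu,\delta$ freely generate a free group. Indeed, write $\pi_{K}=\langle \mu,\mu'\mid \mu\mu'\mu=\mu'\mu\mu'\rangle$ and take $\delta=(\mu')^{4}$. Under the usual map to $SL(2,\Z)$, the elements $\mu,\delta$ go to
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-4&1\end{smallmatrix}\right)$, which freely generate a free group.

Let $Y_{0}$ be the exterior of the Whitehead link. Its two-bridge presentation (see \cite[Chapter 12]{BZ}) is
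\[
\pi_{1}(Y_{0})=\langle a,t\mid [a,\ tat^{-1}a^{-1}t^{-1}at]=1\rangle .
\]
Here $a$ and $t$ are meridians of the two components. The corresponding longitudes are
\[
\ell=tat^{-1}a^{-1}t^{-1}ata^{-1},\qquad c^{-1}=ata^{-1}t^{-1}a^{-1}tat^{-1}.
\]
Let $Y_{1}$ be the Seifert manifold over the annulus with one singular fiber, of order two. Then $\pi_{1}(Y_{1})=\langle u,h\mid [u,h^{2}]=1\rangle$, and the boundary tori have bases $(h^{2},u)$ and $(h^{2},uh)$.

\begin{defn}
Let $Y$ be obtained by gluing the first boundary torus of $Y_{1}$ to $Y_{0}$ so that $h^{2}=t$ and $u=c$. In $\pi_{1}(Y)$ put
\[
b_{k}=a^{h^{k}},\qquad c_{k}=b_{k}^{-1}b_{k+2}\,b_{k}\,b_{k+2}^{-1}\qquad(k\in\Z),
\]
and put $m=ch$, $\nu=m^{2}h^{-2}$.
\end{defn}

\begin{lem}\label{Y}
a) $\pi_{1}(Y)=\langle a,h\mid c_{-2}=c_{0}\rangle$. Moreover $c=c_{-2}$ and $\ell=b_{-2}b_{0}^{-1}b_{2}b_{0}^{-1}$.

b) The two boundary tori of $Y$ have bases $(a,\ell)$ and $(m,\nu)$.

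c) Dehn filling $Y$ along $m$ gives the exterior of a knot $J\subset S^{3}$ with meridian $a$.
\end{lem}

\begin{proof}
We have $tat^{-1}=b_{-2}$ and $t^{-1}at=b_{2}$, which gives the formulas for $c$ and $\ell$. The Whitehead relation becomes
$b_{0}b_{-2}b_{0}^{-1}b_{2}=b_{-2}b_{0}^{-1}b_{2}b_{0}$, that is, $c_{-2}=c_{0}$. This is also the relation $[u,h^{2}]=1$, so a) follows from Van Kampen's theorem. Part b) holds because $(m,\nu)$ and $(h^{2},m)$ generate the same lattice.

The slope $m$ meets the regular fiber $h^{2}$ once, so filling along it turns $Y_{1}$ into a solid torus. The meridian of this solid torus is $h^{2}u^{2}=tc^{2}$. Thus the filling is a $\pm\frac12$ surgery on one component of the Whitehead link. That component is unknotted, which proves c).
\end{proof}

\subsection{Surgery on circles}

\begin{defn}
\emph{Surgery} on a framed circle in an oriented $4$-manifold replaces its neighborhood $S^{1}\times B^{3}$ by $D^{2}\times S^{2}$.
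\end{defn}

Homotopic circles in a $4$-manifold are isotopic, and every circle in an oriented $4$-manifold has two framings. Surgery kills the class of the circle in $\pi_{1}$, raises the Euler characteristic $e$ by two, and preserves the signature $\sigma$. Surgery on a generator of $\pi_{1}(S^{1}\times S^{3})$ gives $S^{4}$ for either framing. The two surgeries on a circle in $S^{4}$ give $S^{2}\times S^{2}$ and $\CP\#\CPb$.

\begin{lem}\label{parity}
Of the two surgeries on a circle in an integral homology $4$-sphere, one has the cohomology ring of $S^{2}\times S^{2}$ and the other has that of $\CP\#\CPb$.
\end{lem}

\begin{proof}
Both results have $H_{1}=0$, $e=4$ and $\sigma=0$. Hence the intersection form is the even or the odd indefinite form of rank two, according as the manifold is spin or not. The exterior of the circle has a unique spin structure, and this extends over $D^{2}\times S^{2}$ for exactly one framing.
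\end{proof}

The next lemma is a local version of the fact that knot surgery can be undone by stabilization; compare \cite{B1}. By the \emph{product framing} of a linear circle in $T^{3}$ we mean the framing given by constant vector fields.

\begin{lem}\label{unknot}
Let $Z$ be a closed $4$-manifold containing $V=S^{1}\times E_{K}$. Suppose that $Z$ contains a $2$-handle attached to $V$ along $\{\mathrm{pt}\}\times\mu$ with the product framing. Then replacing $V$ by $S^{1}\times E_{O}$, matching the circle factors, meridians and longitudes, does not change the diffeomorphism type of $Z$.
\end{lem}

\begin{proof}
Write $E_{K}$ as the exterior in $B^{3}$ of a knotted arc $k$. Parametrize the neighborhood $k\times D^{2}$ by the Seifert framing. Split $S^{1}$ into two intervals $I$ and $I'$. The handle can be identified with $I\times k\times D^{2}$. The union of $V$ and the handle is then the closure of
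\[
(S^{1}\times B^{3})\setminus(I'\times k\times D^{2}),
\]
which is the exterior of a framed arc in $S^{1}\times B^{3}$.

We can unknot this arc, keeping its ends fixed, by using the $S^{1}$ direction to change crossings. A crossing change alters the framing by two full twists relative to the Seifert framing. Since $\pi_{1}SO(3)=\Z/2$, the framed arcs belonging to $K$ and $O$ are isotopic relative to the boundary. An ambient isotopy gives a diffeomorphism between their exteriors which is the identity on the boundary in the above coordinates. Extend it by the identity over the rest of $Z$.
\end{proof}

Recall also that the exterior of the spun $2$-knot of a classical knot has the same group as that knot. Its boundary is $S^{1}\times S^{2}$, with $S^{1}$ a meridian. By Gluck \cite{Gl}, every way of gluing $D^{2}\times S^{2}$ to this exterior gives $S^{4}$.

\section{Finitely Presented Groups}

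We shall use the following four results.

\begin{thm}\label{acyclic}\cite{BDM}
There is a finitely presented acyclic group $G$ containing a copy of every finitely presented group.
\end{thm}

Since $H_{1}(G)=H_{2}(G)=0$, every central extension of $G$ splits.

\begin{thm}\label{NN}\cite{NN}
Every countable group embeds in the commutator subgroup of a two-generator group.
\end{thm}

\begin{thm}\label{WP}\cite{CM}
There is a finitely presented torsion-free group with unsolvable word problem.
\end{thm}

\begin{thm}\label{BF}\cite{BF}
Let $\pi$ be a finitely presented group. There is a bound, depending only on $\pi$, on the number of vertices in a decomposition of $\pi$ as a finite tree of groups in which every edge group is cyclic and is a proper subgroup of both adjacent vertex groups.
\end{thm}

We now fix the data that will be built into our manifolds. Take $G$ as in Theorem \ref{acyclic}, with a finite presentation $\langle g_{j}\mid r_{i}\rangle$. By Theorem \ref{NN}, $G\subset[H,H]$ for a group $H=\langle\alpha,\beta\rangle$. Replace $H$ by the subgroup of $H\times\Z$ generated by $(\alpha,1)$ and $(\beta,1)$. This does not change the commutator subgroup, and it makes $\beta$ and $\alpha\beta$ elements of infinite order.

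Choose words $\gamma_{j}$ in two letters, with both exponent sums zero, such that $\gamma_{j}(\alpha,\beta)=g_{j}$. Let $\rho_{i}$ be the word obtained by substituting the $\gamma_{j}$ in $r_{i}$. Then $\rho_{i}$ also has exponent sums zero, and $\rho_{i}(\alpha,\beta)=1$.

Consider words in letters $\xi_{k}$, $k\in\Z$. For such a word $P$, let $P_{k}$ be the word obtained by adding $k$ to all indices. If $f=(f_{k})$ is a sequence in a group, $P(f)$ denotes the value of $P$ at $\xi_{k}=f_{k}$. Let $P^{1},\dots,P^{q}$ be a list of all the words
\begin{equation}\label{list}
\gamma_{j}(\xi_{0},\xi_{1}),\qquad \rho_{i}(\xi_{0},\xi_{1}),\qquad \gamma_{j}(\xi_{0},\xi_{1})\,\rho_{i}(\xi_{2},\xi_{3}).
\end{equation}
We place them far apart, in the spirit of \cite{NN}, by setting
\begin{equation}\label{R}
n_{l}=10(q+l),\qquad R=P^{1}_{n_{1}}P^{2}_{n_{2}}\cdots P^{q}_{n_{q}}.
\end{equation}
All indices occurring in $R$ lie between $10q+10$ and $20q+3$, and all exponent sums of $R$ are zero.

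\section{Manifolds homology equivalent to $S^{4}$}

Start with $S^{1}\times Y$, and let $x$ denote the class of the circle factor. Take two copies $V_{1},V_{2}$ of $S^{1}\times E_{K}$. Write $z_{i},\mu_{i},\lambda_{i}$ for the circle factor, meridian and longitude of $V_{i}$. Glue them to the two boundary $3$-tori of $S^{1}\times Y$ by the linear maps given by
\begin{equation}\label{glue}
(z_{1},\mu_{1},\lambda_{1})=(\ell,a,x),\qquad (z_{2},\mu_{2},\lambda_{2})=(\nu,x,m).
\end{equation}
The result is a closed orientable $4$-manifold $U$ with $e(U)=0$.

In $\pi_{1}(Y)$ define
\[
d_{k}=R_{k}(b),\qquad e_{k}=b_{k}d_{k}^{-1},\qquad w=e_{-2}\,b_{-1}.
\]
Conjugation by $h$ raises the index of each of $b_{k},c_{k},d_{k},e_{k}$ by one. Let $s$ generate $\pi_{1}(S^{1}\times S^{3})$. We define $\Sig$ by surgery on two disjoint circles in $U\#(S^{1}\times S^{3})$, chosen so as to impose the relations
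\begin{equation}\label{rel}
s=x^{s}h,\qquad w^{s}=a.
\end{equation}
The first circle has an arbitrary framing. The framing of the second is chosen in Lemma \ref{standard}; it does not affect $\pi_{1}(\Sig)$.

\begin{lem}\label{homology}
$\Sig$ is an integral homology $4$-sphere.
\end{lem}

\begin{proof}
The group $H_{1}(S^{1}\times Y)$ is free on $x,a,h$. The map $H_{1}(\partial V_{i})\to H_{1}(V_{i})$ is onto, with kernel generated by $\lambda_{i}$. So attaching $V_{1}$ and $V_{2}$ kills $x$ and $m$, and $m$ is homologous to $h$. Thus $H_{1}(U)$ is generated by $a$. Since $w$ is homologous to $2a$, the relations (\ref{rel}) kill $s$ and $a$, and $H_{1}(\Sig)=0$. Finally $e(\Sig)=-2+4=2$, so $H_{2}(\Sig)=0$ by Poincar\'e duality.
\end{proof}

\begin{lem}\label{standard}
Let $X$ be $S^{2}\times S^{2}$ or $\CP\#\CPb$. The framing of the second circle in (\ref{rel}) can be chosen so that one of the two surgeries on $\Sig$ along $a$ is diffeomorphic to $X$.
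\end{lem}

\begin{proof}
Represent $a$ by a linear circle in a $3$-torus parallel to $\partial V_{1}$, lying just inside $S^{1}\times Y$. Frame it by the product framing together with the normal to that torus. Let $U_{a}$ be the result of surgery on $U$ along this circle. We claim that $U_{a}\cong S^{4}$.

The surgery provides a $2$-handle attached to $V_{1}$ along $\mu_{1}=a$ with the product framing. By Lemma \ref{unknot} we may replace $V_{1}$ by $S^{1}\times E_{O}=D^{2}\times T^{2}$, where $\partial D^{2}=\lambda_{1}=x$.

Next choose an arc in $Y$ joining its two boundary components, whose product with $S^{1}$ misses the surgery region. This product, capped off by $D^{2}\times\{\mathrm{pt}\}$, is the core of a $2$-handle attached to $V_{2}$ along $\mu_{2}=x$ with the product framing. So we may also replace $V_{2}$ by $S^{1}\times E_{O}$. This amounts to filling $Y$ along $\lambda_{2}=m$.

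By Lemma \ref{Y}, $U_{a}$ is therefore obtained from
\[
(S^{1}\times E_{J})\cup(D^{2}\times\partial E_{J})=\partial(D^{2}\times E_{J})
\]
by surgery on a meridian of $J$ with the product framing. Attaching a $3$-dimensional $2$-handle to $E_{J}$ along a meridian gives $B^{3}$. Hence $U_{a}\cong\partial(D^{2}\times B^{3})=S^{4}$, as claimed.

Surgeries on disjoint circles can be done in any order. Thus surgery on $\Sig$ along $a$ is the result of two surgeries on $U_{a}\#(S^{1}\times S^{3})=S^{1}\times S^{3}$. The first circle of (\ref{rel}) now generates the fundamental group, so surgery on it gives $S^{4}$. The two framings of the second circle then give the two choices of $X$.
\end{proof}

\subsection{Fundamental Group Computation for $\Sig$}

Let
\[
A=\langle a,h,x,s\mid c_{-2}=c_{0},\ [x,a]=[x,h]=1,\ s=x^{s}h,\ w^{s}=a\rangle .
\]
By Van Kampen's theorem, $\pi_{1}(\Sig)$ is the quotient of $A*\pi_{1}(V_{1})*\pi_{1}(V_{2})$ by the relations (\ref{glue}). We first derive relations in $A$. Then we construct an action of $A$ which shows that $G$ survives, and finally we pass to $\pi_{1}(\Sig)$.

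\subsubsection{Step 1: Relations in $A$}

Consider the subgroups
\[
Q=\langle a,h\rangle,\qquad B_{k}=\langle b_{j}\mid j\geq k\rangle,\qquad \CE=\langle e_{k}\mid k\in\Z\rangle
\]
of $A$. Note that $d_{k}\in B_{k+10q+10}$ and $e_{k}\in B_{k}$. Put $y=x^{s}$, so that $s=yh$.

\begin{lem}\label{y}
The element $y$ centralizes $B_{0}$, and $w^{y}=b_{-1}$.
\end{lem}

\begin{proof}
Since $x$ centralizes $Q$, the element $y$ centralizes $Q^{s}$. We have $b_{0}=w^{s}\in Q^{s}$. If $b_{k}\in Q^{s}$, then $b_{k}$ commutes with $y$, and so
\[
b_{k+1}=b_{k}^{h}=b_{k}^{yh}=b_{k}^{s}\in Q^{s}.
\]
By induction $B_{0}\subset Q^{s}$. Finally, $w^{y}=w^{sh^{-1}}=b_{-1}$.
\end{proof}

\begin{lem}\label{local}
For every $k$, the element $e_{k}$ centralizes $B_{k+3}$. In particular, $e_{j}$ and $e_{k}$ commute whenever $|j-k|\geq3$.
\end{lem}

\begin{proof}
Let $T$ be the set of $z\in B_{0}$ such that $z^{b_{-1}}\in B_{0}$. Let $z\in T$. By Lemma \ref{y}, $y$ commutes with both $z$ and $z^{b_{-1}}$, and $w=yb_{-1}y^{-1}$. Hence $z^{w}=z^{b_{-1}}$. Since $w=e_{-2}b_{-1}$, this says that $e_{-2}$ commutes with $z$.

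It follows that $z^{b_{-2}}=z^{e_{-2}d_{-2}}=z^{d_{-2}}\in B_{0}$. Conjugating by $h$ gives $(z^{h})^{b_{-1}}\in B_{1}$. Thus $z^{h}\in T$.

The Whitehead relation gives $c_{-1}=c_{1}$, that is, $b_{1}^{b_{-1}}=c_{1}b_{1}\in B_{1}$. So $b_{1}\in T$, and therefore $b_{j}\in T$ for all $j\geq1$. We conclude that $e_{-2}$ centralizes $B_{1}$. Now conjugate by powers of $h$.
\end{proof}

\begin{lem}\label{split}
For every word $P^{l}$ in (\ref{list}) and every $k$, the elements $P^{l}_{k}(e)$ and $P^{l}_{k+2}(e)$ commute modulo the center of $\CE$.
\end{lem}

\begin{proof}
We have $c_{0}=c_{2j}\in B_{2j}$ for every $j$. By Lemma \ref{local}, $c_{0}$ centralizes $\CE$. We now factor $c_{0}$, using $b_{k}=e_{k}d_{k}$ twice.

The elements $e_{0},e_{2}$ commute with $d_{0},d_{2}$. Hence
\[
c_{0}=D_{0}\cdot d_{0}^{-1}d_{2}d_{0}d_{2}^{-1}=D_{0}\cdot S(b),
\]
where $D_{0}=e_{0}^{-1}e_{2}e_{0}e_{2}^{-1}$ and $S$ is the word $R_{0}^{-1}R_{2}R_{0}R_{2}^{-1}$.

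The indices occurring in $S$ lie in the interval $[10q+10,\,20q+5]$. For $k$ in this interval we have $d_{k}\in B_{20q+20}$, and this subgroup is centralized by all $e_{j}$ with $j\leq20q+17$. Therefore
\[
S(b)=S(e)\,S(d),\qquad S(d)\in B_{20q+20}.
\]
The elements $P^{l}_{n_{l}}(e)$ and $P^{l}_{n_{l}+2}(e)$ are words in the $e_{k}$ with $n_{l}\leq k\leq n_{l}+5$. For different $l$ these ranges are at distance at least five, so the corresponding elements commute. Setting
\[
D_{l}=P^{l}_{n_{l}}(e)^{-1}\,P^{l}_{n_{l}+2}(e)\,P^{l}_{n_{l}}(e)\,P^{l}_{n_{l}+2}(e)^{-1}\qquad(1\leq l\leq q),
\]
we obtain
\begin{equation}\label{factor}
c_{0}=D_{0}D_{1}\cdots D_{q}\,S(d).
\end{equation}

Fix $l\geq1$. If $n_{l}-2\leq k\leq n_{l}+7$, then by Lemma \ref{local} the element $e_{k}$ commutes with every factor on the right of (\ref{factor}) other than $D_{l}$. It also commutes with $c_{0}$, and hence with $D_{l}$. For all other $k$, it commutes with $D_{l}$ directly by Lemma \ref{local}. Thus $D_{l}$ is central in $\CE$. Since $h$ normalizes $\CE$, the lemma follows on conjugating by powers of $h$.
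\end{proof}

\begin{lem}\label{central}
For all $i$ and $j$, the elements $\rho_{i}(e_{0},e_{1})$ and $\gamma_{j}(e_{0},e_{1})$ commute modulo the center of $\CE$.
\end{lem}

\begin{proof}
Work modulo the center of $\CE$. Write $\gamma=\gamma_{j}(e_{0},e_{1})$ and $\rho=\rho_{i}(e_{0},e_{1})$, and let a prime denote conjugation by $h^{2}$. Applied to the three types of words in (\ref{list}), Lemma \ref{split} gives
\[
[\gamma,\gamma']=1,\qquad[\rho',\rho'']=1,\qquad[\gamma\rho',\gamma'\rho'']=1 .
\]
Also $[\gamma,\rho'']=1$ by Lemma \ref{local}, since $\rho''$ is a word in $e_{4},e_{5}$. So $\gamma$ commutes with $\gamma'\rho''$. By the third relation, $\rho'$ commutes with $\gamma'\rho''$ too. By the second, $\rho'$ then commutes with $\gamma'$. Hence $\rho$ commutes with $\gamma$.
\end{proof}

\subsubsection{Step 2: An action of $A$}

Let $\Omega=(H\times\N)\sqcup\N$. The group $H$ acts on the first part by right multiplication and on the second part trivially. Put $\Lambda=\Z\times\Omega$, and call $\{k\}\times\Omega$ the \emph{level} $k$. Let $\Lambda_{+}$ be the union of the levels $k\geq0$, and $\Lambda_{-}$ the union of the levels $k<0$. For $g\in H$, let $g[k]$ be the permutation acting as $g$ on level $k$ and trivially elsewhere.

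\begin{lem}\label{action}
There is a homomorphism from $A$ onto a permutation group $\bar A$ of a set $\widehat\Lambda\supset\Lambda$ with the following properties.

a) $\gamma_{j}(e_{0},e_{1})$ acts as $g_{j}[1]$, and $c$ acts trivially.

b) In $\bar A$ we have $\langle x,h\rangle\cong\Z^{2}$ and $\langle \ell,a,x\rangle\cong\Z^{3}$.

c) The subgroup $\langle x,h\rangle$ of $\bar A$ meets both $\langle a\rangle$ and $\{g[1]\mid g\in G\}$ trivially.
\end{lem}

\begin{proof}
For $1\leq l\leq q$, put $p_{l}=g_{j}$ if the word $P^{l}$ is $\gamma_{j}(\xi_{0},\xi_{1})$ or $\gamma_{j}(\xi_{0},\xi_{1})\rho_{i}(\xi_{2},\xi_{3})$. Put $p_{l}=1$ if it is $\rho_{i}(\xi_{0},\xi_{1})$. Define permutations of $\Lambda$ by
\[
(k,\omega)h=(k+1,\omega),\qquad a=\beta[0]\,\alpha[1]\prod_{l=1}^{q}p_{l}[n_{l}+1].
\]
Then $g[k]^{h}=g[k+1]$. The $n_{l}$ are distinct positive multiples of $10$, so $b_{k}$ and $b_{k+2}$ have disjoint supports. Hence every $c_{k}$ is trivial, and the Whitehead relation holds.

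The only level on which both $b_{k}$ and $b_{k+1}$ act nontrivially is $k+1$, where they act as $\alpha$ and $\beta$. So for every word $\theta$ in two letters with exponent sums zero,
\[
\theta(b_{k},b_{k+1})=\theta(\alpha,\beta)[k+1].
\]
It follows that $d_{0}=\prod_{l}p_{l}[n_{l}+1]$, and thus
\[
e_{k}=\beta[k]\,\alpha[k+1].
\]
The same reasoning now gives $\gamma_{j}(e_{0},e_{1})=g_{j}[1]$.

It remains to define $s$ and $x$. The permutation $w=e_{-2}b_{-1}$ preserves every level and agrees with $b_{-1}$ on $\Lambda_{+}$. It acts as $\alpha\beta$ on level $-1$, as $\beta$ on level $-2$, and trivially on all lower levels. So $\Lambda_{-}$ consists of countably infinitely many fixed points of $w$ and countably infinitely many infinite orbits. The same is true of the action of $a$ on level $0$. Choose a bijection from $\Lambda_{-}$ to level $0$ which carries $w$ to $a$.

Define $s$ to be this bijection on $\Lambda_{-}$ and to be $h$ on $\Lambda_{+}$. Then $s$ is a bijection $\Lambda\to\Lambda_{+}$. We have $ws=sa$ on $\Lambda_-$ by construction, and on $\Lambda_+$ because $b_{-1}h=ha$. Let
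\[
\widehat\Lambda=\Lambda\sqcup(\Lambda_{-}\times\N).
\]
Extend $a$, $h$ and the $g[k]$ by the identity. Extend $s$ to a permutation of $\widehat\Lambda$ by
\[
(\zeta,1)s=\zeta\in\Lambda_{-},\qquad(\zeta,n+1)s=(\zeta,n).
\]
Points outside $\Lambda$ are fixed by $w$. Their images under $s$ lie outside $\Lambda_{+}$, and so are fixed by $a$. Therefore $w^{s}=a$ on all of $\widehat\Lambda$.

Finally put $y=sh^{-1}$ and $x=sys^{-1}$, so that $s=x^{s}h$. The permutation $y$ fixes $\Lambda_{+}$ pointwise, so $x$ fixes $\Lambda$ pointwise. Hence $x$ commutes with $a$ and $h$. All relations of $A$ hold, and a) is proved.

The permutation $y$ sends $(\zeta,n+1)$ to $(\zeta,n)$, so $x$ has infinite order. It is supported outside $\Lambda$, while $h$, $a$, $\ell$ and the $g[1]$ are supported in $\Lambda$. No nonzero power of $h$ preserves the levels, whereas $a$ and the $g[1]$ do. On level $-2$ the element $\ell$ acts as $\beta$ and $a$ acts trivially, and on level $0$ the element $a$ acts as $\beta$. Parts b) and c) follow.
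\end{proof}

\subsubsection{Step 3: Subgroups of $\pi_{1}(\Sig)$}

\begin{lem}\label{embed}
There are an embedding $G\subset\pi_{1}(\Sig)$ and a conjugate $a'$ of $a$ such that, for every $v\in G$ of infinite order, the elements $v$ and $a'$ freely generate a free group.
\end{lem}

\begin{proof}
Let $\Phi\subset\CE$ be generated by the elements $\gamma_{j}(e_{0},e_{1})$. By Lemma \ref{action}, sending them to the $g_{j}$ defines a surjection $\Phi\to G$. Its kernel $L$ is the normal closure in $\Phi$ of the elements $\rho_{i}(e_{0},e_{1})$. By Lemma \ref{central}, the subgroup $[L,\Phi]$ is central in $\Phi$.

The central extension $\Phi/[L,\Phi]\to G$ splits. The preimage in $\Phi$ of the image of a splitting is a central extension of $G$ by $[L,\Phi]$, and it splits as well. We obtain a homomorphism $G\to A$ whose composite with $A\to\bar A$ is $g\mapsto g[1]$.

By Lemma \ref{action} b), we can form the amalgamated products
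\[
\Gamma_{1}=\bar A*_{\Z^{3}}(\Z\times\pi_{K}),\qquad \Gamma=\Gamma_{1}*_{\Z^{2}}\pi_{K}.
\]
The first identifies $(\ell,a,x)$ with $(z_{1},\mu_{1},\lambda_{1})$, and the second identifies $(x,h)$ with $(\mu_{2},\lambda_{2})$. In $\bar A$ we have $c=1$, so $m=h$ and $\nu=1$. Thus, if we send $z_{2}$ to $1$, all the relations (\ref{glue}) hold in $\Gamma$. This gives a homomorphism $\pi_{1}(\Sig)\to\Gamma$ compatible with $A\to\bar A$. Since $\bar A$ embeds in $\Gamma$, the composite $G\to A\to\pi_{1}(\Sig)$ is injective.

Choose $\kappa$ in the knot group of $V_{2}$, outside $\langle\mu_{2},\lambda_{2}\rangle$, and put $a'=a^{\kappa}$. By Lemma \ref{action} b) and c), no nonzero power of $v$ or of $a$ maps into $\langle x,h\rangle$. So every nontrivial reduced word in $v$ and $a'$ maps to a reduced word of $\Gamma_{1}*_{\Z^{2}}\pi_{K}$. It is nontrivial by the normal form theorem.
\end{proof}

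Lemmas \ref{homology} and \ref{embed}, with Theorems \ref{acyclic} and \ref{WP}, prove the first assertion of Theorem \ref{main2}.

\begin{rem}
The generator $x$ can be eliminated from $A$. So $A$ is a group with three generators and four relators which contains every finitely presented group.
\end{rem}

\section{Manifolds cohomology equivalent to $S^{2}\times S^{2}$}

Let $X$ be $S^{2}\times S^{2}$ or $\CP\#\CPb$. Choose the framing in the definition of $\Sig$ as in Lemma \ref{standard}, and put $\pi=\pi_{1}(\Sig)$. We now convert the word problem of $\pi$ into a recognition problem, by a geometric form of Rabin's amalgamation argument \cite{R}.

By Theorem \ref{WP}, $G$ contains a finitely presented torsion-free group $G_{0}$ with unsolvable word problem. A word $v$ in the generators of $G_{0}$ represents either the identity or an element of infinite order in $\pi$, and no algorithm decides which.

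Fix an integer $N\geq1$ larger than the bound of Theorem \ref{BF} for $\pi$. Let $W$ be the exterior of the spun knot of the connected sum of $N$ trefoils. The group $\pi_{1}(W)$ is the amalgam of $N$ copies of $\pi_{K}$ along the meridian $\mu$. Let $\delta$ be the element of the first copy chosen in Section 2.1.

Given a word $v$, remove from $\Sig$ a neighborhood $S^{1}\times B^{3}$ of a circle representing $v$. Glue in $W$ so that $\mu=v$, and call the result $\Sig_{v}$. Since $W$ is a homology $S^{1}\times B^{3}$, the manifold $\Sig_{v}$ is an integral homology sphere. Let $X_{v}$ be the result of surgery on $\Sig_{v}$ along a circle representing $a'\delta^{-1}$. We use the framing for which $X_{v}$ has the cohomology ring of $X$; by Lemma \ref{parity} there is exactly one.

\begin{lem}\label{trivial}
If $v=1$ in $G_{0}$, then $\Sig_{v}$ is diffeomorphic to $\Sig$, and $X_{v}$ is diffeomorphic to $X$.
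\end{lem}

\begin{proof}
The circle representing $v$ is isotopic to a standard circle in a ball, so its exterior is $\Sig\#(D^{2}\times S^{2})$. By Gluck's theorem,
\[
\Sig_{v}=\Sig\#\bigl((D^{2}\times S^{2})\cup W\bigr)\cong\Sig\#S^{4}=\Sig .
\]
The meridian normally generates $\pi_{1}(W)$, so $\delta$ is trivial in $\pi_{1}(\Sig_{v})$. The circle $a'\delta^{-1}$ is therefore freely homotopic, and hence isotopic, to the circle $a$ in $\Sig$. By Lemma \ref{standard}, one surgery on this circle gives $X$. By Lemma \ref{parity}, it is the surgery that defines $X_{v}$.
\end{proof}

\begin{lem}\label{nontrivial}
If $v\neq1$ in $G_{0}$, then $\pi_{1}(\Sig_{v})$ is not isomorphic to $\pi$, and $\pi_{1}(X_{v})$ is infinite.
\end{lem}

\begin{proof}
Now $v$ has infinite order, and $\pi_{1}(\Sig_{v})=\pi*_{v=\mu}\pi_{1}(W)$. This is a tree of groups with one vertex $\pi$ and $N$ vertices $\pi_{K}$. Its edge groups are infinite cyclic, and are proper subgroups of the adjacent vertex groups. By the choice of $N$, it is not isomorphic to $\pi$.

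The group $\pi_{1}(X_{v})$ is the quotient of $\pi*\pi_{1}(W)$ by the relations $v=\mu$ and $a'=\delta$. The pair $(v,a')$ is a free basis of a subgroup of $\pi$ by Lemma \ref{embed}, and $(\mu,\delta)$ is a free basis of a subgroup of $\pi_{1}(W)$. Thus $\pi_{1}(X_{v})$ is an amalgamated product over a free group of rank two. In particular it contains $\pi$.
\end{proof}

\subsection{The recognition problem for $\Sig_{v}$ and $X_{v}$}

In dimension four, PL manifolds have unique compatible smooth structures up to diffeomorphism, so we may work with triangulations. Fix once and for all triangulations of $\Sig$ and $W$, and edge loops representing $a'$, $\delta$ and the generators of $G_{0}$. This is a finite amount of data, independent of $v$.

From a word $v$ one can then construct a triangulation of $\Sig_{v}$, and triangulations of both surgeries along $a'\delta^{-1}$. The operations needed are those of Markov's proof: putting loops in general position, taking regular neighborhoods and gluing along $S^{1}\times S^{2}$ (see \cite{BHP}). Computing the two intersection forms identifies $X_{v}$. So the families $\Sig_{v}$ and $X_{v}$ are computable.

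\begin{proof}[Proof of Theorem \ref{main1}]
By Lemmas \ref{trivial} and \ref{nontrivial}, $X_{v}$ is diffeomorphic to $X$ if $v=1$ and has infinite fundamental group otherwise. An algorithm distinguishing these cases would solve the word problem in $G_{0}$.

Now let $M$ be any closed connected smooth $4$-manifold. If $v=1$, then $M\#X_{v}$ is diffeomorphic to $M\#X$. (The orientation of the summand is immaterial, since $X$ has an orientation-reversing diffeomorphism.) If $v\neq1$, then by Grushko's theorem $\pi_{1}(M\#X_{v})$ has larger rank than $\pi_{1}(M\#X)=\pi_{1}(M)$, so the two manifolds are not homeomorphic. Hence $M\#X$ is unrecognizable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The assertion about $\pi_{1}(\Sig)$ was proved in Section 4. By Lemmas \ref{trivial} and \ref{nontrivial}, the homology sphere $\Sig_{v}$ is diffeomorphic to $\Sig$ if $v=1$, and is not homeomorphic to $\Sig$ otherwise. An algorithm recognizing $\Sig$ among homology spheres would again solve the word problem in $G_{0}$.
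\end{proof}

\begin{thebibliography}{BDM}

\bibitem[A]{A} A. Akhmedov, \emph{Construction of new symplectic cohomology $S^{2}\times S^{2}$}, arXiv:math/0611128.

\bibitem[BDM]{BDM} G. Baumslag, E. Dyer and C. F. Miller III, \emph{On the integral homology of finitely presented groups}, Topology \textbf{22} (1983), 27--46.

\bibitem[B1]{B1} R. \.{I}. Baykur, \emph{Dissolving knot surgered elliptic surfaces by classical cobordism constructions}, J. Knot Theory Ramifications \textbf{27} (2018).

\bibitem[B2]{B2} R. \.{I}. Baykur, \emph{Exotic $S^{2}\times S^{2}$ candidates that are just fake}, arXiv:2610.04634.

\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{Bounding the complexity of simplicial group actions on trees}, Invent. Math. \textbf{103} (1991), 449--469.

\bibitem[BHP]{BHP} W. W. Boone, W. Haken and V. Po\'enaru, \emph{On recursively unsolvable problems in topology and their classification}, Contributions to Mathematical Logic, North-Holland, 1968, 37--74.

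\bibitem[BZ]{BZ} G. Burde and H. Zieschang, \emph{Knots}, de Gruyter, 1985.

\bibitem[CL]{CL} A. V. Chernavsky and V. P. Leksine, \emph{Unrecognizability of manifolds}, Ann. Pure Appl. Logic \textbf{141} (2006), 325--335.

\bibitem[CM]{CM} D. J. Collins and C. F. Miller III, \emph{The word problem in groups of cohomological dimension $2$}, Groups St Andrews 1997 in Bath I, London Math. Soc. Lecture Note Ser. \textbf{260}, 1999, 211--218.

\bibitem[F]{F} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[Gl]{Gl} H. Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{104} (1962), 308--333.

\bibitem[Go]{Go} C. McA. Gordon, \emph{On the homeomorphism problem for $4$-manifolds}, New Zealand J. Math. \textbf{52} (2021), 821--826.

\bibitem[HW]{HW} J.-C. Hausmann and S. Weinberger, \emph{Caract\'eristiques d'Euler et groupes fondamentaux des vari\'et\'es de dimension $4$}, Comment. Math. Helv. \textbf{60} (1985), 139--144.

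\bibitem[KLR]{KLR} M. Kegel, S. Y. Li and Q. Ren, \emph{Small undecidable groups and unrecognizable $4$-manifolds}, preprint, 2026.

\bibitem[K]{K} M. A. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. \textbf{144} (1969), 67--72.

\bibitem[M]{M} A. A. Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR \textbf{121} (1958), 218--220.

\bibitem[MT]{MT} R. McKenzie and R. J. Thompson, \emph{An elementary construction of unsolvable word problems in group theory}, Word Problems, North-Holland, 1973, 457--478.

\bibitem[NN]{NN} B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem[R]{R} M. O. Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of Math. \textbf{67} (1958), 172--194.

\bibitem[Sh]{Sh} M. A. Shtan'ko, \emph{On Markov's theorem on the algorithmic nonrecognizability of manifolds}, Fundam. Prikl. Mat. \textbf{11} (2005), 257--259.

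\bibitem[T]{T} M. Tancer, \emph{Simpler algorithmically unrecognizable $4$-manifolds}, arXiv:2310.07421.

\bibitem[W]{W} B. J. Wuebben, \emph{Toward an exotic $S^{2}\times S^{2}$ and an exotic $\CP\#\CPb$}, arXiv:2608.17267.

\end{thebibliography}

\end{document}
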